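\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\field}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{The diameter of a convex polytope can be superlinear\\ in its number of facets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct, for all $d\ge2000$ and $n\ge2^d$, a convex $d$-polytope with at most $n$ facets and diameter at least $\frac{n}{1000}\lfloor\log_{400}\frac d5\rfloor$. In particular, polytopes with $n$ facets can have diameter $\Omega(n\log\log n)$, and the linear Hirsch conjecture is false.

The bound comes from the polars of certain Cayley polytopes. The two families of vertices are placed on nested convex curves, and are coupled to each other at widely separated scales.

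\bigskip\noindent
\textit{Key words:} discrete geometry, convex polytopes, graph diameter, linear Hirsch conjecture, Cayley embedding, prismatoids

\medskip\noindent
\textit{2020 MSC:} 52B05, 52B11, 90C05
\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{diameter} of a convex polytope is the diameter of the graph formed by its vertices and edges. We write $\Delta(d,n)$ for the largest diameter of a $d$-polytope with at most $n$ facets. This function matters in both Combinatorial Geometry and Optimization: the simplex method walks along edges, and no pivot rule can do better than a shortest path (see the surveys \cite{ks,s13}).

The known upper and lower bounds are far apart. Larman \cite{l} proved that $\Delta(d,n)\le2^{d-3}n$ for $d\ge3$. Kalai and Kleitman \cite{kk} gave a quasi-polynomial bound, which Todd \cite{t} sharpened to $(n-d)^{\log_2d}$.

Regarding lower bounds, Hirsch conjectured in 1957 that $\Delta(d,n)\le n-d$. Klee and Walkup \cite{kw} found unbounded polyhedra that exceed this value by a factor of $5/4$. The bounded case was refuted by Santos \cite{s12}, by means of \emph{prismatoids}, that is, polytopes whose vertices all lie on two parallel facets. Matschke, Santos and Weibel \cite{msw} then exceeded the Hirsch bound by a factor of $21/20$, in dimension $20$, and constructed $5$-dimensional prismatoids with $n$ vertices whose bases are at dual distance $\Omega(\sqrt n)$. A counterexample in dimension $19$ is reported in \cite{sw}.

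All lower bounds for polytopes that we are aware of exceed the Hirsch bound by a few percent. They leave open the \emph{linear Hirsch conjecture}, which asserts that $\Delta(d,n)\le Cn$ for a constant $C$ independent of $d$. Superlinear bounds are known in abstract models. Most notably, Eisenbrand, H\"ahnle, Razborov and Rothvo\ss{} \cite{ehrr} obtained $\Omega(n^2/\log n)$ for connected layer families, which retain only a connectivity property of the faces of a polytope.

In this paper we disprove the linear Hirsch conjecture. More precisely, we show that
\[
  \Delta(d,n)\ \ge\ \frac{n}{1000}\left\lfloor\log_{400}\frac d5\right\rfloor,
  \qquad d\ge2000,\quad n\ge2^d .
\]

We view prismatoids as Cayley polytopes, as used in the work of Karavelas and Tzanaki \cite{kt} on the Minkowski sum of two polytopes. They study the sum through the mixed faces of the Cayley polytope of the summands. To prescribe these faces, they place two vertex families on moment-like curves, give each family a coordinate of its own, shrink one family by a small parameter, and add a still smaller perturbation. The faces can then be read off from terms of leading order. We also use terms of leading order, but to control the adjacencies between mixed facets, rather than their number, and we do so at many scales. We work with the polar polytope, so the two families become families of inequalities.

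The basic mechanism is a version of Santos's incidence pattern \cite{s12,msw}. Consider two points, each moving on the boundary of a polygon with many edges. At first, the second point is confined to a small growing rectangle, whose shape depends on the position of the first. The corner of this rectangle hits the boundary at a low place if the first point is low, and at a high place if it is high. Later, the first point is pulled off its boundary by a shrinking rectangle, which depends on the second point by the opposite rule. In between, one of the two points has to traverse a constant fraction of its polygon.

The new step is to run this mechanism many times \emph{on the same inequalities}. We assemble each polygon from twenty smaller ones, recursively, and give every smaller polygon two variables of its own. While these variables are free, the polygon is traversed independently of the others. Once they are forced to vanish, its edges become edges of its parent. Along a path, the first family merges into fewer and fewer polygons, while the second splits into more and more. This schedule is reminiscent of the construction in \cite{ehrr}, and the nesting is related to deformed products \cite{az}. Each level of the recursion costs a constant fraction of all the inequalities.

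In Section \ref{sec:prelim} we fix terminology. Section \ref{sec:chains} introduces the nested polygons. In Section \ref{sec:spindle} we define the polytope and analyze its edges, and in Section \ref{sec:lb} we prove the lower bounds. Section \ref{sec:concl} lists open problems. The proofs of three lemmas of planar geometry are in the Appendix.

\section{Definitions and preliminaries}
\label{sec:prelim}

An inequality is \emph{tight} at a point, or on an edge, if it holds there with equality. The \emph{skeleton} of a polytope is the union of its edges. A \emph{spindle} is a polytope with two vertices $u,v$ such that every facet contains exactly one of them. Its \emph{length} is the graph distance from $u$ to $v$. The polar of a spindle is, up to a projective transformation, a prismatoid, i.e., the Cayley polytope of its two bases.

Our inequalities depend on a large parameter $K$. As in \cite{j}, we treat $K$ as larger than every real number and work in the ordered field $\field=\reals(K)$. The graph of a polytope is determined by the signs of finitely many minors, so the graph over $\field$ is also the graph for every sufficiently large real $K$. An element of $\field$ is \emph{finite} if its absolute value is bounded by a real number, and \emph{infinite} otherwise. A finite element differs by an infinitesimal from a unique real number, its \emph{standard part}.

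\begin{lemma}\label{lem:generic}
Let $f_1,\dots,f_m$ be real linear forms in variables that include $\lambda_1$ and $\lambda_2$, and let $a(i)\in\{1,2\}$. For almost all $\eps\in\reals^m$ the following holds: at every point with $\lambda_1,\lambda_2>0$, those forms $f_i+\eps_i\lambda_{a(i)}$ that vanish are linearly independent.
\end{lemma}

\begin{proof}
Fix a set $S$ of indices. If the forms indexed by $S$ are dependent and vanish at such a point, then $(\eps_i)_{i\in S}$ is a critical value of the map $(-f_i/\lambda_{a(i)})_{i\in S}$. By Sard's theorem, the critical values form a null set.
\end{proof}

\section{Nested convex chains}
\label{sec:chains}

We draw a vector $q=(h,X,Y)$ with $h>0$ as the point $(X/h,Y/h)$ of the plane, and call $1+Y/h$ its \emph{height}. A \emph{line} of slope $a$ is a form $\ell(q)=Y-aX+bh$. The line $\beta(q)=Y+h$ is the \emph{floor}.

\begin{definition}
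A finite set $\Gamma$ of lines is a \emph{chain} if the planar region $\{h=1,\ \ell\ge0\text{ for all }\ell\in\Gamma\}$ has the following properties. Every line of $\Gamma$ defines an edge. The edge over $X=0$ is defined by the floor. The two extreme lines, called \emph{end lines}, have slopes $\pm1/10$. Every vertex satisfies $1/4<|X|<1$.
\end{definition}

Every line of a chain has $|a|\le1/10$ and $1\le b\le11/10$, and every vertex has height less than $3/40$.

Let $\ell_s=Y-a_sX+b_sh$ be a line of $\Gamma$ other than the floor and the end lines, and let $x_s$ be the abscissa of the midpoint of its edge. For $\tau>0$ put
\[
  R_s(q)=\bigl(\ell_s(q)/b_s,\ \ \tau(X-x_sh),\ \ -\tau^2h\bigr).
\]
To \emph{refine} $\Gamma$ at $s$ by a chain $\Gamma'$ is to replace $\ell_s$ by the forms $\ell\circ R_s$, $\ell\in\Gamma'$, scaled so as to be lines. To \emph{shift} $\ell_s$ is to replace it by $\ell_s-\xi h$, where $0\le\xi\le\tau^2$. The next lemma is proved in Appendix \ref{app:refine}.

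\begin{lemma}\label{lem:refine}
Let $\tau$ be sufficiently small in terms of $\Gamma$. If some lines of $\Gamma$ are refined, by arbitrary chains, and some others are shifted, the result is a chain. The vertices of $\Gamma$ move by $O(\tau)$. The vertices that come from a refining chain lie within $O(\tau)$ of the midpoint of the refined edge. The implied constants depend only on $\Gamma$.
\end{lemma}

Fix integers $T,w\ge1$, and put $L=2T$ and $y_0=10^{-3}$. We use chains $\Gamma_0,\dots,\Gamma_L$, symmetric under $X\mapsto-X$. To the right of the floor, $\Gamma_k$ consists of the following, in this order:
\begin{itemize}
\item a group of \emph{inner} lines, whose edges lie below height $\eta_k/2$;
\item a \emph{ramp}, whose edge covers the heights from $\eta_k/2$ to $2y_0$;
\item a group of \emph{outer} lines;
\item the end line.
\end{itemize}
Such chains exist for every $0<\eta_k<y_0$. Take tiny slopes for $0.3<X<0.5$, slope $0.02$ for $0.5<X<0.7$, and slopes between $0.02$ and $0.1$ for $0.7<X<0.9$.

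For $k<L$ each group has five lines. The twenty inner and outer lines of $\Gamma_k$ are called \emph{slots}. In each group the second and fourth slots are \emph{active}, and the other three are \emph{idle}. For $k=L$ each group has $w$ lines, and these are called \emph{leaves}.

Let $\Gamma_L^*=\Gamma_L$, and let $\Gamma_k^*$ be $\Gamma_k$ refined at every slot by $\Gamma_{k+1}^*$, with $\tau=\tau_{k+1}$. The images of leaves are again called leaves. Then $\Gamma_k^*$ is a symmetric chain with
\[
  N_k=4w\cdot20^{L-k}
\]
leaves. The heights of the midpoints of their edges are the \emph{levels} of depth $k$. There are $N_k/4$ \emph{inner} levels, which lie in $(0,\eta_k)$, and $N_k/4$ \emph{outer} levels, which lie in $(y_0,3/40)$. A slot and its mirror image give the same $N_{k+1}$ levels, all within $O(\tau_{k+1})$ of the height of the midpoint of that slot.

We now turn this hierarchy into a system of inequalities. Consider a rooted tree of depth $L$, in which a node of depth $k<L$ has one child for each slot of $\Gamma_k$. A child is active or idle according to its slot. The variables are $\lambda\in\reals$ and a vector $\delta_\nu=(\delta_{\nu,1},\delta_{\nu,2})$ for each node $\nu$. Every node has two \emph{copies} $q_\nu^+,q_\nu^-\in\reals^3$. For the root, $q_\nu^\pm=(\lambda,\pm\delta_\nu)$. If $\nu$ has depth $k$ and is the child of $\pi$ in slot $s$, then
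\[
  q_\nu^\pm=R_s(q_\pi^\pm)\pm(0,\delta_\nu),\qquad\tau=\tau_k .
\]
For every node $\nu$ of depth $k$, and both signs, we impose
\begin{align}
  \ell(q_\nu^\pm)&\ge0&&\text{for each line $\ell\in\Gamma_k$ that is not a slot},\label{equ:A}\\
  h(q_\nu^\pm)&\ge\zeta_k\lambda&&\text{if $k\ge1$}.\label{equ:B}
\end{align}
Each of these inequalities is then relaxed by its own tiny term $\eps_i\lambda$, with $\eps_i>0$. We \emph{attach} \eqref{equ:A} to $\nu$. We attach \eqref{equ:B}, which does not involve $\delta_\nu$, to the parent of $\nu$. An inequality is \emph{below} $\nu$ if it is attached to $\nu$ or to a descendant of $\nu$. Thus there are $2N_k$ leaves below a node of depth $k$, counting both copies.

The constants are chosen from the root down, each one small in terms of those before it. We start with $\zeta_0=1$ and $\eta_0=y_0/2$. Given $\Gamma_{k-1}$ and $\zeta_{k-1}$, we choose in turn:
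\begin{itemize}
\item a threshold $\kappa_k$;
\item $\tau_k\le10^{-4}\kappa_k$, keeping $\sum_k\tau_k\le10^{-4}$;
\item $\zeta_k=\tau_k^2\zeta_{k-1}/2$;
\item the constants for the readings of depth $k$, defined below;
\item $\eta_k$, and then $\Gamma_k$.
\end{itemize}
The $\eps_i$ are chosen last.

The sum of the two copies does not involve the $\delta$'s. We have $q_\nu^++q_\nu^-=2\lambda c_\nu$, where $c_\nu$ is within $10^{-3}$ of $(1,0,0)$ in each coordinate. Adding up the inequalities for the two copies shows that every solution satisfies $\lambda\ge0$ and
\begin{equation}\label{equ:bounded}
  0\le h(q_\nu^\pm)\le2.01\lambda,\qquad|X(q_\nu^\pm)|\le23\lambda,\qquad|Y(q_\nu^\pm)|\le3\lambda .
\end{equation}

\begin{definition}
A \emph{state} is a solution with $\lambda>0$, together with a set of nodes declared \emph{closed}. We require that the root is not closed, that the children of a closed node are closed, and that $\delta_\nu=0$ for every closed $\nu$. The \emph{own} inequalities of a non-closed node are those attached to it and those below its closed children.
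\end{definition}

With the ancestors of $\nu$ fixed, its own inequalities define a polygon in the $\delta_\nu$-plane. This polygon is a lens bounded by two chains that face each other.

Let $y_\nu$ be the smaller of the heights of $q_\nu^+$ and $q_\nu^-$. A node of depth $k$ is \emph{inner} if $y_\nu\le\eta_k$, \emph{outer} if $y_\nu\ge y_0$, and \emph{middle} otherwise. For $k\ge1$, it is \emph{regular} if $h(q_\nu^\pm)\ge\kappa_k\lambda$ for both signs. Finally, a vector $\delta$ is \emph{steep} if $|\delta_1|\le|\delta_2|/10$, and \emph{flat} if $2|\delta_2|\le|\delta_1|\le4|\delta_2|$.

The following two lemmas hold in every state. They are proved in Appendix \ref{app:lens}.

\begin{lemma}\label{lem:lens}
Let $\nu$ be a non-closed node of depth $k$.
\begin{enumerate}
\item At most one copy of $\nu$ has height $\le1/10$. At most two own inequalities of $\nu$ are tight, and their gradients with respect to $\delta_\nu$ are independent.
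\item If $\nu$ is middle, then at most one own inequality is tight, and it is a ramp of the lower copy.
\item Let $y_\nu$ be a level. If $k<L$, assume that the two children that give this level are closed. Then every tight own inequality is a leaf of that level.
\item For every active slot $s$ there is a fixed interval $U_s$, shared with its mirror image, that lies strictly between the levels of the two neighboring idle slots. If the child of $\nu$ in slot $s$ is not regular, then $y_\nu\in U_s$. In particular, $\nu$ is then not middle.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:aim}
Let $\nu$ be an active node, all of whose children are closed.
\begin{enumerate}
\item If $\nu$ is regular and closed, then no inequality below $\nu$ is tight.
\item Let $\nu$ be regular and non-closed, with a tight inequality below it. Then $y_\nu$ is smaller than all levels if $\delta_\nu$ is steep, and larger than all levels if $\delta_\nu$ is flat.
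\item Let $\nu$ be non-closed, with two tight inequalities below it, and let $\delta_\nu$ be steep or flat. Then $\nu$ is not regular, and its parent has at most one tight own inequality.
\end{enumerate}
\end{lemma}

The last ingredient is a concave function that takes a majority vote. Let $I$ be a set of $m$ nodes of depth $k\ge1$. Only the sizes $m=1$ and $m=20^{2k-L-1}$ will occur. Put $\theta_k=y_0\zeta_k/2$. For each subset $S\subseteq I$ of size $\lceil m/2\rceil$ and each choice of signs $\sigma:S\to\{+,-\}$, consider the form
\[
  \varphi=o_\varphi\lambda+\theta_k^{-1}\sum_{\nu\in S}\beta\bigl(q_\nu^{\sigma(\nu)}\bigr).
\]
Add one more form, the \emph{cap} $\varphi=\lambda$, for which $o_\varphi=1$ and $S=\emptyset$. The \emph{reading} $\rho_I$ is the minimum of all these forms.

To fix the constants, choose $M\ge1$ so large that the following two statements hold in all dimensions up to $m$.
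\begin{itemize}
\item An affinely dependent family of $0/1$ vectors has a nonzero integer affine dependence $\alpha$ with $\|\alpha\|_1\le M$.
\item If a family of $0/1$ vectors spans affinely, and $|\langle v-v',x\rangle|\le1$ for all $v,v'$ in it, then $\|x\|_1\le M$.
\end{itemize}
Choose the offsets $o_\varphi$, other than that of the cap, in $(0,10^{-4}/M)$, so that all offsets are linearly independent over $\mathbb Q$. Choose $\gamma>0$ smaller than all offsets, and such that $|\sum\alpha_\varphi o_\varphi|>2M\gamma$ for every nonzero integer vector $\alpha$ with $\|\alpha\|_1\le M$. Finally, we require $\eta_k\le\gamma\theta_k/(3m)$.

We have $\gamma\lambda\le\rho_I\le\lambda$. Call the reading \emph{low} if $\rho_I\le\lambda/1000$, and \emph{high} if $\rho_I\ge(1-\gamma)\lambda$. Call a form \emph{nearly minimal} if $\varphi\le\rho_I+\gamma\lambda$. A copy of height at least $y_0$ contributes about $2\lambda$ or more to a form. Hence nearly minimal forms involve only the lower copies of inner and middle nodes. Let $v_\varphi$ be the $0/1$ vector, indexed by the middle nodes of $I$, that records which of them occur in $\varphi$.

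\begin{lemma}\label{lem:reading}
In every state in which no node of $I$ is closed:
\begin{enumerate}
\item The vectors $v_\varphi$ of the nearly minimal forms are affinely independent.
\item If the reading is neither low nor high, these vectors do not span affinely.
\item If the reading is low, at least half of the nodes of $I$ are not outer. If it is high, at least half are not inner.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=1$, and let $x$ be the vector of values $\beta/\theta_k$ at the lower copies of the middle nodes. By \eqref{equ:bounded}, the inner nodes contribute at most $\gamma$ to a form. Hence $o_\varphi+\langle v_\varphi,x\rangle$ is within $2\gamma$ of $\rho_I$ for every nearly minimal $\varphi$. An affine dependence $\alpha$ would give $|\sum\alpha_\varphi o_\varphi|\le2M\gamma$, contrary to the choice of $\gamma$. This proves (i).

If the reading is not high, the cap is not nearly minimal. Then $|\langle v_\varphi-v_{\varphi'},x\rangle|\le5\cdot10^{-4}/M$ for all nearly minimal $\varphi,\varphi'$. If the vectors span affinely, it follows that $\|x\|_1\le5\cdot10^{-4}$, and the reading is low. This proves (ii).

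If the reading is low, a minimal form exhibits $\lceil m/2\rceil$ nodes that are not outer. If $\lceil m/2\rceil$ nodes are inner, they give a form of value at most $10^{-4}+\gamma$, so the reading is not high. This proves (iii).
\end{proof}

\section{The spindle and its edges}
\label{sec:spindle}

Take two trees as above, with separate variables, and write $\lambda_1,\lambda_2$ for their variables $\lambda$. We give each node $\nu$ an even positive integer $t(\nu)$, its \emph{time}, in the following increasing order. The root of tree 2 comes first. Then come the \emph{phases} $j=1,\dots,T$. With $k=L+1-j$, phase $j$ lists:
\begin{itemize}
\item the idle nodes of depth $k$ in tree 1, all at the same time;
\item the active nodes of depth $j$ in tree 2, one at a time;
\item the active nodes of depth $k$ in tree 1, one at a time;
\item the idle nodes of depth $j$ in tree 2, all at the same time.
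\end{itemize}
All remaining nodes come last, at a common time. By the \emph{nodes of phase $j$} we mean the active nodes in this list. Partition those in tree 1 into \emph{blocks} $I(\omega)$ of size $20^{k-j}$, one block for each node $\omega$ of the phase in tree 2. For $\nu\in I(\omega)$, put $I(\nu)=\{\omega\}$.

The two trees are coupled by a \emph{gate} at every node. For the nodes $\omega$ (in tree 2) and $\nu$ (in tree 1) of a phase, the gates are
\begin{align}
  K^{t(\omega)}|\delta_{\omega,1}|&\le3\rho_{I(\omega)},&
  K^{t(\omega)}|\delta_{\omega,2}|&\le\lambda_1,\label{equ:gate2}\\
  K^{-t(\nu)}|\delta_{\nu,1}|&\le3\lambda_2,&
  K^{-t(\nu)}|\delta_{\nu,2}|&\le\lambda_2+100\rho_{I(\nu)}.\label{equ:gate1}
\end{align}
Any other node $\nu$ has the gate $K^{-t(\nu)}\|\delta_\nu\|_\infty\le\lambda_2$ if it is in tree 1, and $K^{t(\nu)}\|\delta_\nu\|_\infty\le\lambda_1$ if it is in tree 2. A gate stands for a finite list of linear inequalities. Each of them is relaxed by its own term $\eps_i\lambda_a$, where $a$ is the tree that does not contain the node.

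Let $P$ be the set of solutions of all the inequalities with $\lambda_1+\lambda_2=1$.

\begin{lemma}\label{lem:size}
$P$ is a spindle of dimension $d_T=1+4(20^{L+1}-1)/19<5\cdot400^T$, with at most $4N_0+2^{d_T/2}$ facets.
\end{lemma}

\begin{proof}
By \eqref{equ:bounded}, $P$ is bounded. All inequalities are strict when $\lambda_1=\lambda_2=1/2$ and the $\delta$'s vanish, which gives the dimension. If $\lambda_1=0$, then \eqref{equ:bounded} and the gates of tree 2 force all $\delta$'s to vanish. Hence the face $\lambda_1=0$ is a vertex $u$, and likewise $\lambda_2=0$ defines a vertex $v$. The inequalities of tree 1 and the gates of tree 2 are tight at $u$ and not at $v$. For all others the reverse holds.

There are $4N_0$ leaves. Each of the fewer than $d_T/2$ nodes contributes at most $16+2\cdot3^m$ further inequalities, where $m=20^{L-1}\le d_T/80$. Since $d_T\ge1685$, their total number is below $2^{d_T/2}$.
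\end{proof}

For a point $p\in P$ other than $u$ and $v$, put $r=\lambda_1/\lambda_2$. The \emph{aperture} of a node $\nu$ is $K^{t(\nu)}/r$ in tree 1, and $r/K^{t(\nu)}$ in tree 2. The node is \emph{open} at $p$ if its aperture is infinite, \emph{closed} if it is infinitesimal, and \emph{switching} otherwise. As $r$ grows, the nodes of tree 1 close and those of tree 2 open.

Let $t'$ and $t''$ be the first and last times of the nodes of phase $j$. The \emph{window} of the phase is the set of points with $K^{t'-1}\le r\le K^{t''+1}$. The order of the times gives the following facts at every point of this window.
\begin{itemize}
\item[(W1)] The nodes of depth less than $k$ in tree 1, and less than $j$ in tree 2, are open. The idle nodes of these two depths, and all deeper nodes, are closed. At most one node is switching, and it is a node of phase $j$.
\item[(W2)] No inequality in the gate of an open node is tight. If a node $\nu$ of any phase is not open, then all nodes of $I(\nu)$ are open.
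\end{itemize}

We next isolate the terms of leading order at a point $p$ of a window. Choose $\sigma_1,\sigma_2\in\field$ such that $\lambda_a/\sigma_a$ has a positive standard part. If a node $\nu$ is switching, choose them so that $\sigma_1/\sigma_2=K^{t(\nu)}$. Measure $\lambda_a$, and the $\delta$'s of the non-closed nodes of tree $a$, in units of $\sigma_a$. Measure $\delta_\nu$, for a closed node $\nu$, in units of $K^{t(\nu)}\sigma_2$ in tree 1 and $K^{-t(\nu)}\sigma_1$ in tree 2. Divide each inequality by $\sigma_a$, where $\eps_i\lambda_a$ is its relaxation term. Discard the gates of open nodes. All coordinates and coefficients are now finite, and their standard parts give a real \emph{limit point} $\bar p$ and a real \emph{limit system}.

In the limit system, the powers of $K$ have disappeared from the gates, and the variables of a closed node occur only in its gate. Thus $\bar p$ determines a state of each tree. Heights, readings, regularity, steepness and flatness at $p$ will always refer to these states. An inequality that is tight at $p$ is also tight at $\bar p$.

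There are only finitely many limit systems, and we choose the $\eps_i$ so that Lemma \ref{lem:generic} applies to all of them. Then the inequalities tight at $p$ have independent limit forms, and so are themselves independent. This has two consequences.
\begin{itemize}
\item[(W3)] Exactly $d_T$ inequalities are tight at a vertex in a window. If $p$ is a point of the skeleton in a window, then the limit forms of the inequalities tight at $p$ vanish on a linear space of dimension at most $2$.
\end{itemize}

The next lemma is the central step. It says that, on the skeleton, nearly every open node that is not middle sits at a vertex of its lens.

\begin{lemma}\label{lem:count}
Let $p$ be a point of the skeleton in a window. For an open node $\pi$, let $e(\pi)$ be the number of its own inequalities that are tight at $p$. Let $D$ be the sum of $2-e(\pi)$ over all open nodes that are not middle.
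\begin{enumerate}
\item If no node is switching, then $D=0$.
\item Suppose that $\nu$ is switching. Let $J\le4$ be the number of tight inequalities below $\nu$, plus the number of coordinates of $\delta_\nu$ that have a tight gate inequality. Then $D\le J-2$. If the reading of $I(\nu)$ is neither low nor high, then $D\le J-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with the limit forms of the tight inequalities. The variables of \emph{type} $a$ are $\lambda_a$, the $\delta$'s of the open nodes of tree $a$, and the $\delta$'s of the closed nodes of the other tree. By (W2), the own inequalities of the open nodes of tree $a$, and the gates of the closed nodes of the other tree, involve only variables of type $a$.

Every other tight inequality lies below the switching node $\nu$ or in its gate. A gate has positive width, so each coordinate is tight on at most one side. For each coordinate of $\delta_\nu$ that has tight gate inequalities, keep one of them and subtract it from the others. The differences involve variables of one type only.

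Let $V_a$ be the space of values of the variables of type $a$ on which all these forms of type $a$ vanish, differences included. There remain $J$ forms on $V_1\oplus V_2\oplus\reals^2$. By (W3), $\dim V_1+\dim V_2\le J$. If no node is switching, the bound is $2$. The point $\bar p$ provides a vector with $\lambda_a>0$ in each $V_a$. It is therefore enough to construct a family of solutions in $V_1\oplus V_2$, with $\lambda_1=\lambda_2=0$, that has $D$ independent parameters, or $D+1$ if the reading of $I(\nu)$ is neither low nor high.

We assign the $\delta$'s of the open nodes in order of increasing depth. At each depth we first treat the nodes $\pi$ that are not middle. By Lemma \ref{lem:lens}(i), the tight own forms of $\pi$ can be made to vanish, and this leaves $2-e(\pi)$ free parameters.

Next we treat the middle nodes of that depth. By Lemma \ref{lem:lens}(ii), and since a ramp is not parallel to the floor, we can make the tight own form of such a node vanish and also prescribe the value of $\beta$ on its lower copy. The node lies in at most one of the sets $I(\cdot)$. Consider such a set, all of whose nodes are open. By Lemma \ref{lem:reading}(i), we can prescribe the values at its middle nodes so that all the forms $\varphi$ that are nearly minimal at $\bar p$ take a common value. If the reading is neither low nor high, Lemma \ref{lem:reading}(ii) leaves an additional free parameter. At any other middle node we prescribe the value $0$.

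A tight gate inequality that involves a reading comes from a nearly minimal form, because the $\eps_i$ are much smaller than $\gamma$. Hence the differences formed above vanish. For the same reason, the tight gate forms for one coordinate of a closed node all demand the same value of that coordinate, and we give it that value. Distinct choices of the parameters give distinct solutions, so the proof is complete.
\end{proof}

\begin{lemma}\label{lem:level}
Let $p$ be a point of the skeleton in the window of phase $j$. Let $\pi$ be an open node such that $y_\pi$ is a level. Suppose either that $\pi$ is a node of phase $j$, or that $\pi$ is the parent of such a node and the level comes from an idle slot. Then a leaf of that level below $\pi$ is tight at $p$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lens}(iii) and (W1), it suffices to show that $e(\pi)\ge1$. Suppose that $e(\pi)=0$. The node $\pi$ is not middle, so $D\ge2$. By Lemma \ref{lem:count}, some node $\nu$ is switching, $J=4$, and the reading of $I(\nu)$ is low or high. Moreover, every open node other than $\pi$ is middle or has two tight own inequalities.

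Both coordinates of $\delta_\nu$ are tight in the gate, so $\delta_\nu$ is steep or flat by \eqref{equ:gate2} and \eqref{equ:gate1}. By Lemma \ref{lem:aim}(iii), $\nu$ is not regular, and its parent has at most one tight own inequality. By Lemma \ref{lem:lens}(iv), this parent is not middle. So the parent is $\pi$, and $y_\pi$ lies in one of the intervals $U_s$. Both alternatives of the hypothesis exclude this.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $p$ be a point of the skeleton in a window. Suppose that $\nu$ is switching and that no inequality below $\nu$ is tight at $p$. Then the reading of $I(\nu)$ is low or high. In tree 2, $\delta_\nu$ is steep if the reading is low and flat if it is high. In tree 1, $\delta_\nu$ is flat if the reading is low and steep if it is high.
\end{lemma}

\begin{proof}
Here $J\le2$. By Lemma \ref{lem:count}, $J=2$ and the reading is low or high. Thus $\delta_\nu$ is a corner of its gate, and the claim is read off from \eqref{equ:gate2} and \eqref{equ:gate1}.
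\end{proof}

\section{Lower bounds}
\label{sec:lb}

Consider a shortest edge path from $u$ to $v$. Along it, $r$ goes from $0$ to $\infty$, and it is monotone on each edge. Stop the path when $r$ first reaches the upper end of the window of phase $j$, and start it at the last earlier point where $r$ equals the lower end. Call this subpath $\Pi_j$. It lies within the window. An inequality is \emph{visited} if it is tight somewhere on $\Pi_j$.

If a level lies strictly between the values of $y_\pi$ at two points of $\Pi_j$, then $y_\pi$ equals that level at some point in between. Indeed, for a level $y$, the sign of $y_\pi-y$ is the sign of the minimum of the two linear forms $\beta(q_\pi^\pm)-y\,h(q_\pi^\pm)$.

\begin{lemma}\label{lem:phase}
The subpath $\Pi_j$ visits at least $N_0/120$ leaves.
\end{lemma}

\begin{proof}
Let $k=L+1-j$, and let $Z_a$ be the number of visited leaves in tree $a$. The \emph{mass} of a node of depth $i$ is $N_i$. In each tree, the nodes of phase $j$ have total mass $\frac25N_0$. A block $I(\omega)$ has the same total mass $N_j$ as $\omega$. Call a node of the phase \emph{spoiled} if it fails to be regular at some point of $\Pi_j$.

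\smallskip
\emph{Spoiled nodes.} Suppose that the spoiled children of a node $\pi$ belong to $g$ of the four mirror pairs of active slots. By Lemma \ref{lem:lens}(iv), $y_\pi$ enters $g$ different intervals $U_s$. It therefore passes through all levels of at least $g-1$ idle slots. If the children have mass $N$, then Lemma \ref{lem:level} shows that at least $(g-1)N$ leaves below $\pi$ are visited. The spoiled children have total mass at most $2gN$. Summing over the parents, the total mass $S_a$ of the spoiled nodes in tree $a$ satisfies
\begin{equation}\label{equ:spoiled}
  S_a\le2Z_a+N_0/10 .
\end{equation}

\smallskip
\emph{Entries and exits.} Let $\nu$ be an unspoiled node of the phase. Say that an edge is \emph{free} for $\nu$ if a gate inequality of $\nu$ is tight on it, and no inequality below $\nu$ is tight on it.

Suppose that an edge contains a point of the window at which $\nu$ is not open. Then the edge is free for $\nu$, or an inequality below $\nu$ is tight on it. Otherwise, by (W2), $\delta_\nu$ would occur in no inequality tight on the edge, and the edge would have dimension at least $2$. By Lemma \ref{lem:aim}(i), the edge is free if $\nu$ is closed at that point.

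So at every point of $\Pi_j$ on a non-free edge, either $\nu$ is open, or it is switching and has a tight inequality below it. Lemmas \ref{lem:level} and \ref{lem:lens}(iii) now give the following.
\begin{itemize}
\item[$(*)$] If $y_\nu$ passes through a level along a stretch of edges that are not free for $\nu$, then a leaf of that level below $\nu$ is visited.
\end{itemize}

Now let $p$ be a vertex of $\Pi_j$ at which a free edge meets a non-free edge. A gate inequality of $\nu$ is tight at $p$, so $\nu$ is not open. Hence $\nu$ is switching, and an inequality below it is tight at $p$. Points of the free edge sufficiently close to $p$ have the same limit point as $p$. We apply Lemma \ref{lem:corner} at such a point, and then Lemma \ref{lem:aim}(ii). The reading of $I(\nu)$ at $p$ is low or high, and $y_\nu$ is as follows:
\begin{center}
\begin{tabular}{l|ll}
 & low reading & high reading\\\hline
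$\nu$ in tree 2 & below all levels & above all levels\\
$\nu$ in tree 1 & above all levels & below all levels
\end{tabular}
\end{center}

Let $\omega$ be an unspoiled node of the phase in tree 2. It is closed at the start of $\Pi_j$ and open at the end. Let $p_\omega$ be the vertex at which the last edge that is free for $\omega$ ends. Every $\nu\in I(\omega)$ is open at $p_\omega$ and closed at the end of $\Pi_j$. If $\nu$ is unspoiled, let $p_\nu$ be the vertex at which the first later edge that is free for $\nu$ begins. The table applies to $\omega$ at $p_\omega$ and to $\nu$ at $p_\nu$. Between these two vertices, $(*)$ applies to both nodes.

Suppose first that the reading of $I(\omega)$ at $p_\omega$ is low. Then $y_\omega$ is below all levels there. By Lemma \ref{lem:reading}(iii), at least half of the nodes of the block are not outer at $p_\omega$. Let $\nu$ be an unspoiled one among them, and look at $p_\nu$.
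\begin{itemize}
\item If the reading of $\{\omega\}$ is high, then $\omega$ is not inner. So $y_\omega$ has passed through all inner levels.
\item If it is low, then $y_\nu$ is above all levels. So $y_\nu$ has passed through all outer levels.
\end{itemize}

Suppose next that the reading of $I(\omega)$ at $p_\omega$ is high. Then $y_\omega$ is above all levels there, and at least half of the nodes of the block are not inner. Again let $\nu$ be an unspoiled one among them, and look at $p_\nu$.
\begin{itemize}
\item If the reading of $\{\omega\}$ is low, then $\omega$ is not outer. So $y_\omega$ has passed through all outer levels.
\item If it is high, then $y_\nu$ is below all levels. So $y_\nu$ has passed through all inner levels.
\end{itemize}

In both cases, either $N_j/4$ leaves below $\omega$ are visited, or $N_k/4$ leaves are visited below each unspoiled node in some half of $I(\omega)$.

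\smallskip
\emph{Counting.} Let $S(\omega)$ be the mass of the spoiled nodes in $I(\omega)$. We have shown that at least $\frac14(N_j/2-S(\omega))$ leaves are visited below $\omega$ or below its block. Sum over the unspoiled $\omega$ and use \eqref{equ:spoiled}:
\[
  4(Z_1+Z_2)\ \ge\ \frac12\Bigl(\frac25N_0-S_2\Bigr)-S_1\ \ge\ \frac{N_0}{20}-Z_2-2Z_1 .
\]
Hence $Z_1+Z_2\ge N_0/120$.
\end{proof}

\begin{theorem}\label{thm:spindle}
For all integers $T,w\ge1$ there is a spindle of dimension $d_T<5\cdot400^T$, with at most $16\cdot400^Tw+2^{d_T/2}$ facets, whose length is at least $T\bigl(400^Tw/30-d_T\bigr)$.
\end{theorem}

\begin{proof}
We take $P$, for a sufficiently large real $K$. Its size is given by Lemma \ref{lem:size}, with $N_0=4\cdot400^Tw$. By (W3), at most $d_T$ inequalities are tight at the start of $\Pi_j$, and each later vertex of $\Pi_j$ adds at most one new tight inequality. By Lemma \ref{lem:phase}, $\Pi_j$ contains at least $N_0/120-d_T$ vertices. The $T$ windows are pairwise disjoint, which gives the bound.
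\end{proof}

We can now state the main result of the paper.

\begin{theorem}\label{thm:main}
For all $d\ge2000$ and $n\ge2^d$,
\[
  \Delta(d,n)\ \ge\ \frac{n}{1000}\left\lfloor\log_{400}\frac d5\right\rfloor .
\]
In particular, there are polytopes with at most $n$ facets and diameter $\Omega(n\log\log n)$, and no constant $C$ satisfies $\Delta(d,n)\le Cn$ for all $d$ and $n$.
\end{theorem}

\begin{proof}
Let $T=\lfloor\log_{400}(d/5)\rfloor$, so that $T\ge1$ and $d_T<d$. Let $w=\lfloor n/(32\cdot400^T)\rfloor$. Since $n\ge2^d$, we have $400^Tw\ge n/33$. Take the product of the spindle of Theorem \ref{thm:spindle} with a cube of dimension $d-d_T$. This is a $d$-polytope with at most $n/2+2^{d/2}+2d\le n$ facets. Its diameter is at least $T(n/990-d)\ge Tn/1000$. For the last assertion, take $d=\lfloor\log_2n\rfloor$.
\end{proof}

\section{Summary and open problems}
\label{sec:concl}

We have shown that $\Delta(d,n)=\Omega(n\log d)$ for $n\ge2^d$, so the diameter of a polytope is not bounded by any linear function of its number of facets. The bound comes from spindles in which every path between the two apices visits a constant fraction of all facets in each of $\Theta(\log d)$ phases. We have made no attempt to optimize the constants.

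The condition $n\ge2^d$ is caused by the readings, which are minima of exponentially many forms. A replacement of polynomial size would give diameter $\Omega(n\log n)$. For fixed $d$, the coefficient of $n$ is now known to lie between $\Omega(\log d)$ and Larman's $2^{d-3}$, and it would be interesting to know whether it grows at least like a power of $d$. The polynomial Hirsch conjecture is not affected by our construction.

\appendix

\section{Proof of Lemma \ref{lem:refine}}
\label{app:refine}

Set $h=1$. For a line $\ell=Y-aX+bh$ of $\Gamma'$ we have
\[
  \frac{b_s}{b}\,\ell\circ R_s=\ell_s-\frac{b_s}{b}\bigl(a\tau(X-x_s)+\tau^2\bigr).
\]
So every new or shifted line has coefficients within $O(\tau)$ of those of the line it replaces. Consecutive lines of $\Gamma$ have different slopes. Hence the boundary of the new region consists of one piece for each line of $\Gamma$, in the same order, and the pieces meet within $O(\tau)$ of the old vertices.

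For a refined line $\ell_s$, put $X=x_s+\tau z$. Its piece is given by $\ell_s=\tau^2b_s\,g(z)$, where $g(z)=\max_{\ell\in\Gamma'}(az+1)/b\ge1$. The point $(z,-1)/g(z)$ lies on the boundary of the region of $\Gamma'$, and $\ell$ attains the maximum exactly when it passes through this point. As $z$ increases, the point runs through the part of that boundary with $Y<0$. This part contains all vertices of $\Gamma'$, and they are reached for $|z|<2$. Thus all lines of $\Gamma'$ define edges, and the vertices between them satisfy $|X-x_s|<2\tau$.

The floor and the end lines of $\Gamma$ are unchanged, and the condition $1/4<|X|<1$ is open. So the result is a chain.\qed

\section{Proof of Lemmas \ref{lem:lens} and \ref{lem:aim}}
\label{app:lens}

We take $\lambda=1$ and $\eps=0$. Each assertion is proved by showing that certain equalities and closed conditions have no common solution. Since the solution set is bounded, the assertions persist for all sufficiently small $\eps_i$. We begin with two observations.

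\smallskip
\emph{The chain of a copy.} Let $\nu$ be a non-closed node of depth $k$, and let $q$ be one of its copies. For a closed child, the inequalities \eqref{equ:A} below it refine the corresponding slot of $\Gamma_k$ by $\Gamma_{k+1}^*$. The floor of this child gives it an $h$-coordinate of at least $\tau_{k+1}^2h(q)\ge2\zeta_{k+1}$. So \eqref{equ:B} is strict for it, and likewise for every closed node. For a non-closed child, \eqref{equ:B} shifts the slot by $\xi=b_s\zeta_{k+1}/h(q)\le\tau_{k+1}^2$. By Lemma \ref{lem:refine}, the own inequalities on $q$ that can be tight form a chain.

\smallskip
\emph{The opposite copy.} Suppose that $q=(h,X,Y)$ has height at most $1/10$, and let $q'=2c_\nu-q$ be the other copy. Then $Y\le-0.9h$, and the end lines give $|X|\le2h$. Every line $\ell$ of any chain therefore satisfies $\ell(q)\le0.4h$. By \eqref{equ:bounded},
\begin{equation}\label{equ:opposite}
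  \ell(q')=2\ell(c_\nu)-\ell(q)>1 .
\end{equation}
So no own inequality on $q'$ is tight. Taking $\ell=\beta$ shows that $q'$ has height greater than $1/10$.

\begin{proof}[Proof of Lemma \ref{lem:lens}]
(i) If one copy has height at most $1/10$, then only lines of its chain can be tight. At most two of them are, and their slopes differ. Otherwise only end lines can be tight, at most one on each copy. They cannot be the same line $\ell$, since $\ell(q)+\ell(q')=2\ell(c_\nu)>0$. In both cases the gradients are independent.

(ii) At heights in $[\eta_k,y_0]$, the boundary of the chain consists of interior points of the two ramps.

(iii) The two leaves of the level are own inequalities on the lower copy. They confine it to the segment that joins the midpoints of their edges. On this segment every other line of $\Gamma_k^*$ is positive. As in the first observation, the inequalities \eqref{equ:B} are strict there as well.

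(iv) Let $U_s$ be an open interval that contains the heights of the edge of $s$, and whose closure lies strictly between the heights of the midpoints of the two neighboring edges. Both copies of $\nu$ satisfy all lines of $\Gamma_k$. If the child in slot $s$ is not regular, then some copy $q$ has $\ell_s(q)/h(q)\le1.1\kappa_{k+1}/\zeta_k$. For small $\kappa_{k+1}$ this forces $q$ to be close to the edge of $s$, so its height lies in $U_s$. By the second observation, this height is $y_\nu$. For small $\tau_{k+1}$, the levels of the two neighboring slots lie on either side of $U_s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:aim}]
Let $\nu$ have depth $k$, and be the child of $\pi$ in slot $s$. By \eqref{equ:bounded}, the coordinates $(X,Y)$ of a copy of $\nu$ differ from $\pm\delta_\nu$ by at most $50\tau_k\le\kappa_k/200$.

(i) Here $|X|,|Y|\le h/200$ on both copies, so every line of $\Gamma_k^*$ is positive.

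(ii) Consider a copy with $h\ge\kappa_k$ that lies on an edge of $\Gamma_k^*$. If the edge is not the floor, then $|X|\ge h/4$ and $|Y|\le4|X|$, so $\delta_\nu$ is not steep. If the edge is bounded, then $|X|\le h$ and $|Y|\ge0.92h$, so $\delta_\nu$ is not flat. Hence in the steep case the copy lies on the floor, and $y_\nu=0$. In the flat case it lies on an end line, and so is above all levels. The other copy has height greater than $1/10$, by \eqref{equ:opposite}.

(iii) Suppose first that the two tight inequalities are on different copies. By \eqref{equ:opposite} they are the two different end lines, say $\ell(q_\nu^+)=0$ and $\ell'(q_\nu^-)=0$. Then $\ell'(q_\nu^+)=2\ell'(c_\nu)$. Solving for the coordinates of $q_\nu^+$ gives $|X|\ge9.9$ and $|Y|\le1.3$. Thus $\delta_\nu$ is neither steep nor flat, a contradiction.

So one copy $q$ lies at a vertex of $\Gamma_k^*$. If $h(q)\ge\kappa_k$, the estimates in (ii) again show that $\delta_\nu$ is neither steep nor flat. Hence $h(q)<\kappa_k$, and $\nu$ is not regular.

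Let $(h',X',Y')$ be the corresponding copy of $\pi$. As in the proof of Lemma \ref{lem:lens}(iv), it is close to the edge of $s$. Suppose that $\pi$ has two tight own inequalities. Then this copy is at a vertex of its chain. For small $\kappa_k$ and $\tau_k$, Lemma \ref{lem:refine} shows that the vertex is an endpoint of the shifted edge of $s$. Therefore $h(q)=\zeta_k\le\tau_k^2h'/2$, and $|X'-x_sh'|\ge ch'$ for some $c>0$ that depends only on $\Gamma_{k-1}$. The coordinates $X$ and $Y$ of $q$ are at most $h(q)$ in absolute value. The definition of $R_s$ now gives
\[
  |\delta_{\nu,1}|\ge(c\tau_k-\tau_k^2)h',\qquad|\delta_{\nu,2}|\le2\tau_k^2h' .
\]
For small $\tau_k$ this vector is neither steep nor flat, a contradiction.
\end{proof}

\end{document}
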